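\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title[Weak mixing for polygonal billiards]{A Short Proof of Weak Mixing for Polygonal Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Chaika and Forni that the polygons with weakly mixing billiard flow form a dense $G_\delta$ set, and of the results on translation surfaces from which they derive it. The proof shows that every irrational polygon is weakly mixing, as OpenAI recently proved for triangles. It consists of an energy inequality for angular Fourier modes and one approximation step. A logarithmic cutoff in a stretched metric yields approximations of any bounded eigenfunction for which the error term in the inequality tends to zero.
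\end{abstract}

\maketitle

\section{Introduction}

How chaotic can a billiard be if the walls of the table are straight? This paper concerns weak mixing, that is, ergodicity of the product of the flow with itself. Call a polygon \emph{rational} if the angle between any two of its sides lies in $\pi\Q$, and \emph{irrational} otherwise. We prove the following.

\begin{thm}\label{thm:billiard}
The billiard flow in a polygon is weakly mixing if and only if the polygon is irrational. In particular, for every $n\geq 3$ the $n$-gons with weakly mixing billiard flow form a dense $G_\delta$ set, of full measure, in the space of all $n$-gons.
\end{thm}

The dense $G_\delta$ statement was conjectured by E.~Gutkin and A.~Katok \cite{GK} and is the main theorem of J.~Chaika and G.~Forni \cite{CF}. Our purpose is to give it a short proof.

A polygon $P$ is here a compact connected planar region bounded by finitely many disjoint simple closed polygonal curves. The billiard flow acts on $P\times S^1$, with incoming and outgoing vectors at a side identified by the mirror law. It is defined off the null set of orbits that meet a vertex, and it preserves the Liouville measure, which is the normalized product of area and angle. Theorem~\ref{thm:billiard} refers to this measure.

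S.~Kerckhoff, H.~Masur and J.~Smillie \cite{KMS} obtained ergodicity for a dense $G_\delta$ set of polygons, and Ya.~Vorobets \cite{Vo} gave explicit ergodic examples. Both works approximate the table by rational polygons. So does \cite{CF}, where the input on rational polygons comes from Teichm\"uller dynamics, through the results of \cite{EM}, \cite{EMM}, \cite{CE} and large deviation estimates for the Kontsevich--Zorich cocycle. A different, analytic, approach uses Fourier series in the direction variable. With it, G.~Forni and N.~Moll \cite{FM} showed that on a flat surface with non-rational holonomy every invariant function with a certain Sobolev regularity is constant. OpenAI then removed the regularity assumption and proved that every irrational triangle is ergodic \cite{O1} and weakly mixing \cite{O2}. These two papers are the closest to ours, and we follow their general scheme. They are stated for triangles, but their analytic part does not appear to depend on the number of sides. Our contribution is thus the proof rather than the added generality. The arguments are compared in \S\ref{subsec:outline}.

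The same proof gives the two theorems of \cite{CF} on translation surfaces. Let $F^t_\theta$ denote the straight line flow in direction $\theta$ on a compact connected translation surface, endowed with its normalized area.

\begin{thm}\label{thm:product}
On every translation surface, the flow $F^t_\theta\times F^t_\phi$ is ergodic for almost every $(\theta,\phi)\in S^1\times S^1$.
\end{thm}

\begin{thm}\label{thm:eigen}
Fix a translation surface and a real number $\alpha\neq0$. For almost every $\theta\in S^1$, the flow $F^t_\theta$ is ergodic and does not have $\alpha$ as an eigenvalue.
\end{thm}

The ergodicity in Theorem~\ref{thm:eigen} is due to \cite{KMS}, and it too is reproved here. All three theorems follow from one statement on flat surfaces with cone points, whose terms are defined in Section~\ref{sec:background}. For the double of an irrational triangle it is contained in \cite{O2}.

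\begin{thm}\label{thm:flat}
The geodesic flow of a flat surface has no non-zero eigenvalue. Every invariant $L^2$ function is, in each connected flat chart, a function of the direction alone.
\end{thm}

\subsection{Organization of the paper}
Section~\ref{sec:background} fixes notation and ends with an outline of the proof. Section~\ref{sec:prep} contains the energy inequality and a lemma on the distance to the cone points. Section~\ref{sec:key} proves the key proposition, on the approximation of eigenfunctions. Theorems~\ref{thm:flat}, \ref{thm:eigen} and~\ref{thm:product} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:billiard} in Section~\ref{sec:billiard}. Only textbook facts are used without proof.

\subsection{Open questions}
Our argument uses the continuity of translations on an unknown $L^2$ function, and so gives no rate. It also sees only absolutely continuous measures. It therefore leaves the following questions open, the second of which is raised in \cite{CF}.

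\begin{ques}
Can one give an explicit rate of weak mixing for polygons whose angles satisfy a Diophantine condition?
\end{ques}

\begin{ques}
Can ergodicity be replaced by unique ergodicity in Theorem~\ref{thm:product}?
\end{ques}

\section{Background}\label{sec:background}

Let $G^t$ be a measure-preserving flow on a standard probability space, and let $\alpha\in\R$. An \emph{$\alpha$-eigenfunction} is an $f\in L^2$ such that $f\circ G^t=e^{i\alpha t}f$ in $L^2$ for every $t$. We call $\alpha$ an \emph{eigenvalue} if there is a non-zero such $f$. There are at most countably many eigenvalues, because $L^2$ is separable. We use two classical facts (see \cite{CFS}, \cite{KT}).

\begin{itemize}
\item[(E1)] For $\varphi\in L^2$, the averages $\frac1n\int_0^n e^{-i\alpha t}\varphi\circ G^t\,dt$ converge in $L^2$ to the orthogonal projection of $\varphi$ on the space of $\alpha$-eigenfunctions.
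\item[(E2)] The product of two ergodic flows is ergodic if and only if they have no common non-zero eigenvalue. In particular, an ergodic flow with no non-zero eigenvalue is weakly mixing.
\end{itemize}

A \emph{flat surface} is a closed connected oriented surface with a metric that is Euclidean outside a finite set $\Sigma$ of cone points, of arbitrary positive angles. Marking a point if necessary, we assume $\Sigma\neq\emptyset$. Let $M$ be the complement of $\Sigma$ and $SM$ its unit tangent bundle. An oriented flat chart gives coordinates $(x,\theta)=(x_1,x_2,\theta)$ on $SM$. A change of chart moves $x$ by a rigid motion and adds a constant to $\theta$. Let $\mu$ be the probability measure on $SM$ proportional to $dx\,d\theta$. Norms and inner products are those of $L^2(\mu)$.

The vector fields
\[
X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad
Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2
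\]
do not depend on the chart. They commute and are skew-symmetric on $C_c^\infty(SM)$. The field $X$ generates the \emph{geodesic flow} $\Phi^t$. The field $Y$ generates the sideways flow $\Psi^t$, which is conjugate to $\Phi^t$ by a quarter turn of the fibers. Both flows are defined almost everywhere, preserve $\mu$, and act strongly continuously on $L^2(\mu)$.

Derivatives are taken in the sense of distributions on $SM$, so test functions vanish near the cone points. If $(g\circ\Phi^t-g)/t$ converges in $L^2$ on the compact subsets of an open set as $t\to0$, then the limit is $Xg$ on that set. The same holds for $\Psi^t$ and $Y$. Let $\W$ be the space of compactly supported $u\in L^2(SM)$ with $Xu,Yu\in L^2(SM)$. In a chart this condition says that $\partial_1u,\partial_2u\in L^2$. Hence a partition of unity and mollification show that $C_c^\infty(SM)$ is dense in $\W$ for the norm $\|u\|+\|Xu\|+\|Yu\|$.

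Every $u\in L^2(SM)$ is the orthogonal sum of its \emph{modes}
\[
u_k(x,\theta)=\frac1{2\pi}\int_0^{2\pi}e^{-ik\tau}u(x,\theta+\tau)\,d\tau,\qquad k\in\Z .
\]
The operators
\[
D_\pm=X\mp iY=e^{\pm i\theta}(\partial_1\mp i\partial_2)
\]
shift the modes by one: $D_\pm u_k=(D_\pm u)_{k\pm1}$. They go back to V.~Guillemin and D.~Kazhdan \cite{GuKa} and, on flat surfaces, to \cite{Fo97} and \cite{FM}.

\subsection{Outline of proof}\label{subsec:outline}
An integration by parts gives, for $u\in\W$,
\[
\|D_\pm u_k\|^2\leq\alpha^2\|u_k\|^2+4\,\|(X-i\alpha)u\|\,\|Yu\|
\]
(Lemma~\ref{lem:energy}). For an $\alpha$-eigenfunction $f$ the last term is formally zero, and without that term the inequality gives Theorem~\ref{thm:flat} in a few lines. The difficulty is that $f$ is merely measurable. We show that a bounded $f$ is a limit of functions $u\in\W$ for which the product $\|(X-i\alpha)u\|\,\|Yu\|$ tends to zero (Proposition~\ref{prop:key}).

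To do so, we shrink the direction of the flow and stretch the transverse direction by the same large factor $T$. This does not affect the product. In the new metric a short transverse average of $f$ has small transverse derivative, and it satisfies the eigenfunction equation except near the cone points. Since points in dimension two have zero capacity, a logarithmic cutoff removes the exceptional region at small cost. The cost is uniform in $T$ because it depends only on an area bound.

Lemma~\ref{lem:energy} is a sharp form of the coefficient estimate in \cite[\S3]{O2}. Fourier tails, scales of sizes $T$ and $1/T$, and the gain from smoothing a fixed $L^2$ function all appear in \cite{O1} or \cite{O2}. There, however, the product of the two norms is only shown to be bounded. The proof in \cite{O2} therefore needs a localized estimate and an a priori bound on the gradient of each mode. It then pairs an equation for the Fourier tail of $f$ with long orbit averages, and takes two successive weak limits, applying the a priori bound again between them. A last argument with plane waves excludes $\alpha\neq0$. Proposition~\ref{prop:key}, which is the new point here, makes these steps unnecessary.

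The stretching is the Teichm\"uller deformation. The idea of studying an invariant function in the deformed metrics is found in the work of Forni \cite{Fo02} and R.~Trevi\~no \cite{Tr}, but we need no control on how these metrics degenerate. The logarithmic cutoff is classical.

\section{Some preparatory results}\label{sec:prep}

\subsection{An energy inequality}

\begin{lem}\label{lem:energy}
For all $u\in\W$, $\alpha\in\R$ and $k\in\Z$,
\[
\|D_\pm u_k\|^2\leq\alpha^2\|u_k\|^2+4\,\|(X-i\alpha)u\|\,\|Yu\| .
\]
\end{lem}

\begin{proof}
By density we may assume $u\in C_c^\infty(SM)$. Put $L=X-i\alpha$ and $A_\pm=L\mp iY=D_\pm-i\alpha$. Since $L$ and $Y$ are skew-symmetric and commute, $\langle Lw,Yw\rangle$ is real for every $w\in C_c^\infty(SM)$. Therefore
\begin{equation}\label{eq:normal}
\|A_+w\|=\|A_-w\| .
\end{equation}
The case $\alpha=0$, $w=u_k$ gives $\|D_+u_k\|=\|D_-u_k\|$, so it suffices to treat $D_-$.

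Take $w=\sum_{j\geq k}u_j$, which is again in $C_c^\infty(SM)$. As $D_+$ raises modes and $D_-$ lowers them,
\[
A_+w=-i\alpha u_k+\sum_{j>k}(A_+u)_j,\qquad
A_-w=D_-u_k+\sum_{j\geq k}(A_-u)_j .
\]
In each expression the terms are mutually orthogonal. Hence \eqref{eq:normal} gives
\begin{align*}
\|D_-u_k\|^2-\alpha^2\|u_k\|^2
&\leq\sum_{j>k}\Big(\|(A_+u)_j\|^2-\|(A_-u)_j\|^2\Big)\\
&=-4\sum_{j>k}\operatorname{Re}\big\langle (Lu)_j,\,i(Yu)_j\big\rangle
\leq4\,\|Lu\|\,\|Yu\| . \qedhere
\end{align*}
\end{proof}

\subsection{Stretching the distance to the cone points}
For $z=(x,v)\in SM$ and $\xi=(a,b)\in\R^2$, let $z+\xi$ be the image of $z$ under the time-one map of $aX+bY$. Thus $x$ moves along the straight segment with initial velocity $av+bv^\perp$, and $v$ is carried parallel. The point $z+\xi$ is undefined exactly when this segment reaches $\Sigma$. In this notation $\Phi^tz=z+(t,0)$ and $\Psi^sz=z+(0,s)$. For $T\geq1$ set
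\[
|\xi|_T=\sqrt{T^{-2}a^2+T^2b^2},\qquad
d_T(z)=\inf\{|\xi|_T: z+\xi\text{ is undefined}\}.
\]
Since $T^{-1}|\xi|\leq|\xi|_T\leq T|\xi|$, we have
\begin{equation}\label{eq:compare}
T^{-1}\operatorname{dist}(x,\Sigma)\leq d_T(z)\leq T\operatorname{dist}(x,\Sigma).
\end{equation}

\begin{lem}\label{lem:dist}
There is a constant $C$, depending only on the surface, such that the following hold for all $T\geq1$.
\begin{enumerate}
\item[(a)] If $|\xi|_T+|\xi'|_T<d_T(z)$, then $(z+\xi)+\xi'$ is defined and equals $z+(\xi+\xi')$.
\item[(b)] The function $d_T$ is locally Lipschitz, with $|Xd_T|\leq T^{-1}$ and $|Yd_T|\leq T$ almost everywhere.
\item[(c)] $\mu\{d_T<r\}\leq Cr^2$ for all $r>0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Identify $T_xM$ with $\R^2$ by the frame $(v,v^\perp)$. The exponential map at $x$ is defined on the ellipse $\{|\xi|_T<d_T(z)\}$, and it is a local isometry there because $M$ is flat. So it sends the segment from $\xi$ to $\xi+\xi'$ to a geodesic of $M$, and the constant frame to a parallel frame.

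(b) By (a), $d_T(z+\xi)\geq d_T(z)-|\xi|_T$ whenever $|\xi|_T<d_T(z)$. If $|\xi|_T<d_T(z)/2$, we may also apply this to $z+\xi$ and $-\xi$, and we get
\begin{equation}\label{eq:lip}
|d_T(z+\xi)-d_T(z)|\leq|\xi|_T .
\end{equation}
Rotating a vector by an angle $\tau$ changes its $|\cdot|_T$-norm by a factor of at most $1+T^2|\tau|$. Hence rotating $v$ by $\tau$ changes $d_T$ by at most this factor. So $d_T$ is locally Lipschitz, and \eqref{eq:lip} gives the bounds on its derivatives.

(c) Suppose $d_T(z)<r$. Then a segment joins $x$ to a cone point, has no cone point in its interior, and has components $\xi$ with $|\xi|_T<r$ in the frame $(v,v^\perp)$. The point $z$ is determined by $\xi$ and by the direction $\phi$ in which this segment leaves the cone point. Here $\phi$ ranges over a union of circles whose total length is the sum $\Theta$ of the cone angles.

The map $(\phi,\xi)\mapsto z$ is defined on an open set. Write $\xi=\ell e^{i\psi}$, and use flat coordinates along the segment with the cone point at the origin. The map is then given by
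\[
x=\ell e^{i\phi},\qquad\theta=\phi+\pi-\psi ,
\]
so $dx\,d\theta=\ell\,d\ell\,d\phi\,d\psi=d\phi\,d\xi$. Thus it preserves volume locally, and the volume of an image is at most that of the original set. The ellipse $\{|\xi|_T<r\}$ has area $\pi r^2$ for every $T$. Hence the set $\{d_T<r\}$ has $dx\,d\theta$-volume at most $\Theta\pi r^2$.
\end{proof}

\section{The key proposition}\label{sec:key}

\begin{prop}\label{prop:key}
Let $f$ be an $\alpha$-eigenfunction of the geodesic flow with $|f|\leq1$. For every $\epsilon>0$ there exist $T\geq1$ and $u\in\W$ such that
\[
\|u-f\|\leq2\epsilon,\qquad
\|(X-i\alpha)u\|\leq\epsilon/T,\qquad
\|Yu\|\leq2\epsilon T .
\]
\end{prop}

\begin{proof}
Fix a positive integer $N$ with $e^2C/N\leq\epsilon^2$, where $C$ is as in Lemma~\ref{lem:dist}, and put $\delta=e^{-3N}$. By strong continuity we can then choose $T\geq 1$ so large that, with $h=\delta/T$,
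\begin{equation}\label{eq:cont}
\|f\circ\Psi^s-f\|\leq\epsilon\delta\qquad\text{for }0\leq s\leq h .
\end{equation}
Write $d=d_T$. We shall take $u=\chi g$, where
\[
g=\frac1h\int_0^hf\circ\Psi^s\,ds,\qquad
\chi=\min\Big\{1,\ \max\Big\{0,\ 2+\frac{\log d}{N}\Big\}\Big\}.
\]

\smallskip
\noindent\emph{The average.}
We have $|g|\leq1$ and $Yg=(f\circ\Psi^h-f)/h$. So \eqref{eq:cont} gives
\begin{equation}\label{eq:g}
\|g-f\|\leq\epsilon,\qquad\|Yg\|\leq\epsilon T .
\end{equation}
Fix $t\in\R$. If $d(z)>\delta+|t|/T$, then Lemma~\ref{lem:dist}(a) shows that
\[
\Psi^s\Phi^tz=z+(t,s)=\Phi^t\Psi^sz\qquad\text{for }0\leq s\leq h .
\]
Since $f$ is an eigenfunction and $\Psi^s$ preserves $\mu$, Fubini's theorem gives $g(\Phi^tz)=e^{i\alpha t}g(z)$ for almost every such $z$. Letting $t\to0$, we obtain
\begin{equation}\label{eq:eq}
(X-i\alpha)g=0\qquad\text{on the open set }U=\{d>\delta\}.
\end{equation}

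\smallskip
\noindent\emph{The cutoff.}
The function $\chi$ is locally Lipschitz and equals $1$ on $\{d\geq e^{-N}\}$. It is supported in $\{d\geq e^{-2N}\}$, which by \eqref{eq:compare} is a compact subset of $U$. By Lemma~\ref{lem:dist}(b), almost everywhere
\[
|X\chi|\leq K/T,\quad|Y\chi|\leq KT,\qquad\text{where }
K=\frac{1}{Nd}\,\mathbf 1_{\{e^{-2N}\leq d<e^{-N}\}} .
\]
By Lemma~\ref{lem:dist}(c), the integral of $d^{-2}$ over a shell $\{e^{-j-1}\leq d<e^{-j}\}$ is at most $e^2C$. The set where $K\neq0$ consists of $N$ such shells, so $\|K\|^2\leq e^2C/N\leq\epsilon^2$. Also $\|1-\chi\|^2\leq Ce^{-2N}\leq\epsilon^2$. Thus
\begin{equation}\label{eq:chi}
\|1-\chi\|\leq\epsilon,\qquad\|X\chi\|\leq\epsilon/T,\qquad\|Y\chi\|\leq\epsilon T .
\end{equation}

\smallskip
\noindent\emph{The product.}
Since $\chi$ has compact support in $U$, the Leibniz rule and \eqref{eq:eq} show that $u=\chi g$ belongs to $\W$, with
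\[
(X-i\alpha)u=(X\chi)g,\qquad Yu=(Y\chi)g+\chi\,Yg .
\]
Moreover $u-f=\chi(g-f)-(1-\chi)f$. As $|f|,|g|,|\chi|\leq1$, the three required bounds follow from \eqref{eq:g} and \eqref{eq:chi}.
\end{proof}

\section{Proof of Theorems \ref{thm:flat}, \ref{thm:eigen} and \ref{thm:product}}\label{sec:main}

\subsection{Flat surfaces}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $f$ be an $\alpha$-eigenfunction. Since $|f|$ is invariant, the truncations $f\,\mathbf 1_{\{|f|\leq R\}}$ are $\alpha$-eigenfunctions, and they converge to $f$ in $L^2$. After scaling, we may therefore assume $|f|\leq1$.

Proposition~\ref{prop:key} gives functions $u^{(n)}\in\W$ with $u^{(n)}\to f$ in $L^2$ and $\|(X-i\alpha)u^{(n)}\|\,\|Yu^{(n)}\|\to0$. By Lemma~\ref{lem:energy},
\[
\limsup_{n\to\infty}\|D_\pm u^{(n)}_k\|\leq|\alpha|\,\|f_k\| .
\]
Since $D_\pm u_k^{(n)}\to D_\pm f_k$ as distributions, $D_\pm f_k$ belongs to $L^2$ and
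\begin{equation}\label{eq:modes}
\|D_\pm f_k\|\leq|\alpha|\,\|f_k\|\qquad\text{for all }k\in\Z .
\end{equation}

If $\alpha=0$, then \eqref{eq:modes} says that $\partial_1f_k=\partial_2f_k=0$ in every chart. So each $f_k$, and hence $f$, depends only on $\theta$ in every connected chart.

Suppose $\alpha\neq0$. Since $2X=D_++D_-$, the $k$-th mode of the equation $Xf=i\alpha f$ reads
\[
2i\alpha f_k=D_+f_{k-1}+D_-f_{k+1}.
\]
With \eqref{eq:modes} this gives $2\|f_k\|\leq\|f_{k-1}\|+\|f_{k+1}\|$. So the non-negative sequence $(\|f_k\|)_{k\in\Z}$ is convex. It tends to zero as $k\to\pm\infty$, and therefore vanishes. Hence $f=0$.
\end{proof}

\subsection{Translation surfaces}
A translation surface is a flat surface with an atlas on $M$ whose changes of chart are translations. Then $SM=M\times S^1$ and $\Phi^t(x,\theta)=(F^t_\theta x,\theta)$.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
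For $\beta\in\R$, let $\Pi^\beta_\theta$ be the orthogonal projection of $L^2(M)$ on the $\beta$-eigenfunctions of $F^t_\theta$. Fix $\varphi\in L^2(M)$ and consider the functions
\[
(x,\theta)\longmapsto\frac1n\int_0^ne^{-i\beta t}\varphi(F^t_\theta x)\,dt .
\]
By (E1), they converge in $L^2(SM)$ to a $\beta$-eigenfunction $f$ of $\Phi^t$, and for each fixed $\theta$ they converge in $L^2(M)$ to $\Pi^\beta_\theta\varphi$. Passing to a subsequence, we see that $\Pi^\beta_\theta\varphi=f(\cdot,\theta)$ for almost every $\theta$.

Take $\beta=\alpha$ and $\beta=0$, and recall that $M$ is connected. Theorem~\ref{thm:flat} shows that, for almost every $\theta$, we have $\Pi^\alpha_\theta\varphi=0$ and $\Pi^0_\theta\varphi$ is constant. The theorem follows by letting $\varphi$ run through a countable dense subset of $L^2(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
By (E1), ergodicity of $F^t_\theta\times F^t_\phi$ can be tested on the ergodic averages of a countable dense family of functions. So the set of ergodic pairs $(\theta,\phi)$ is measurable. By Theorem~\ref{thm:eigen}, $F^t_\theta$ is ergodic for almost every $\theta$. Fix such a $\theta$, and apply Theorem~\ref{thm:eigen} to each of the countably many non-zero eigenvalues of $F^t_\theta$. For almost every $\phi$, the flow $F^t_\phi$ is ergodic and has none of them as an eigenvalue, so the product is ergodic by (E2). Fubini's theorem concludes the proof.
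\end{proof}

\section{Proof of Theorem \ref{thm:billiard}}\label{sec:billiard}

\subsection{Setup}
Let $P$ be a polygon. For each side $e$, let $R_e$ be the linear part of the reflection in $e$. Glue two oppositely oriented copies of $P$ along corresponding sides. The result is a flat surface, the \emph{double} of $P$, and we let $\Sigma$ be its set of vertices. Near an interior point of a side $e$, a flat chart is obtained by laying the second copy down as the mirror image of the first in $e$. Folding the two copies onto $P$ sends $\mu$ to the Liouville measure and the geodesic flow to the billiard flow. So an $\alpha$-eigenfunction of the billiard flow lifts to an $\alpha$-eigenfunction of the geodesic flow with the same norm.

\begin{proof}[Proof of Theorem \ref{thm:billiard}]
By Theorem~\ref{thm:flat}, the billiard flow has no non-zero eigenvalue. Since the interior of $P$ is connected, the same theorem shows that every invariant $L^2$ function has the form $(x,v)\mapsto c(v)$. In a chart across a side $e$, its lift equals $c(v)$ on one side of $e$ and $c(R_ev)$ on the other. This lift does not depend on $x$, so $c=c\circ R_e$ almost everywhere.

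If $P$ is irrational, then some product $R_eR_{e'}$ is a rotation by an irrational multiple of $\pi$, and so $c$ is constant. Thus the flow is ergodic, and it is weakly mixing by (E2). If $P$ is rational, then the $R_e$ generate a finite group. Any non-constant bounded function on $S^1$ invariant under this group is invariant under the flow, which is therefore not ergodic.

Finally, the vertex coordinates identify the space of $n$-gons with an open subset of $\R^{2n}$. The $n$-gons with a prescribed list of angles form a relatively closed null set. The rational $n$-gons are the union of countably many of these sets. Hence the irrational $n$-gons form a $G_\delta$ set of full measure, which is in particular dense. Since rationality depends only on the angles, the same holds if polygons are normalized to have area one or are taken up to similarity.
\end{proof}

\end{document}
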